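\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\def\CC{\mathbb C} \def\RR{\mathbb R} \def\ZZ{\mathbb Z} \def\NN{\mathbb N}
\def\cC{\mathcal C} \def\cD{\mathcal D} \def\cP{\mathcal P} \def\cA{\mathcal A}
\def\al{\tilde\alpha} \def\eps{\varepsilon}
\DeclareMathOperator{\Hom}{Hom} \DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\cone}{cone} \DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\Sdim}{Sdim} \DeclareMathOperator{\gldim}{gldim}
\DeclareMathOperator{\Ai}{Ai} \DeclareMathOperator{\Bi}{Bi}
\renewcommand{\Re}{\operatorname{Re}} \renewcommand{\Im}{\operatorname{Im}}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Ex}[Thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[The minimal exponent is computed by a divisor]{The minimal exponent of an isolated singularity is computed by a divisor}
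\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a holomorphic germ in $\CC^n$ with an isolated critical point. We show that its minimal exponent $\al$ is one of the ratios $\nu_i/N_i$ of any projective log resolution which is an isomorphism outside the origin. For isolated singularities, this answers a question of Musta\c t\u a and Popa that goes back to Lichtin. The tools are stability conditions whose central charges are oscillatory integrals, and Floer cohomology of vanishing cycles in a Poincar\'e metric. On the way we prove that the Fukaya--Seidel category of $f$ has upper Serre dimension and global dimension $n-2\al$.
\end{abstract}

\maketitle

\section*{Introduction}

There are two classical ways to locate the poles of $\int|f|^{2s}\square$. The first uses the Bernstein--Sato polynomial $b_f$. The largest root of $b_f(s)/(s+1)$ is written $-\al$, and $\al$ is called the minimal exponent. The second uses a log resolution $\pi$, with
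$$\operatorname{div}(f\circ\pi)=\sum N_iE_i,\qquad \operatorname{div}(\pi^*dx)=\sum(\nu_i-1)E_i .$$
They are linked by the equality $\min(1,\al)=\min_i\nu_i/N_i$ of Lichtin and Koll\'ar \cite{Li,Ko}. When $\al>1$, that is for rational singularities, the resolution only gives $\al=(\nu_i+l)/N_i$ for some $i$ and some $l\in\NN$. Whether one can always take $l=0$ has remained open.

In this paper we work under the following hypotheses:
\begin{enumerate}
\item the germ $f:(\CC^n,0)\to(\CC,0)$, $n\geq2$, has an isolated critical point;
\item the log resolution $\pi$ is projective, and is an isomorphism outside the origin.
\end{enumerate}
We prove that \emph{$\al=\nu_i/N_i$ for some $i$} (Theorem \ref{Thm:main}). Non-isolated singularities are not treated.

The two sides are compared through a third quantity, the rate at which the Serre functor of the Fukaya--Seidel category $\cC$ of $f$ shifts degrees. Using a maximum principle given in Section \ref{sect:families}, we lift the integrals $\int e^{-\lambda f}dx$ to a family of stability conditions on $\cC$. When $\lambda$ turns once around infinity, this family is transformed by the Serre functor, up to a shift. A Liouville argument then shows that \emph{the upper Serre dimension and the global dimension of $\cC$ are both $n-2\al$} (Theorem \ref{Thm:serre}). In particular $\cC$ determines $\al$.

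In Section \ref{sect:resolution} we read the same rate on the resolution. If $\al$ were not one of the ratios, a band in the Milnor fibre would separate the ratios below $\al$ from those above. We show that the first part is invisible to the Floer cohomology of the vanishing cycles, and that the second part gives the wrong rate.

\section{Poles and oscillatory integrals}

Let $B$ be a Milnor ball for $f$, let $\mu$ be the Milnor number, and fix a small $\eta>0$. Throughout,
$$z=r+i\theta,\qquad\lambda=e^z .$$
We identify the groups $H_n(B,B\cap f^{-1}(\eta e^{-i\theta}))$, $\theta\in\RR$, with one lattice $H\simeq\ZZ^\mu$. For $\gamma\in H$ and a holomorphic $n$-form $\omega$, put $I_z(\gamma,\omega)=\int_\gamma e^{-\lambda f}\omega$.

\begin{Thm}\label{Thm:malgrange}
\textsc{Malgrange} \cite{Ma74,Ma75}, see also \cite{AGV}. When $r\to\infty$ and $\theta$ is bounded, there is an asymptotic expansion
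$$I_z(\gamma,\omega)\sim\sum_\alpha p_{\alpha,\gamma,\omega}(z)\,e^{-\alpha z},$$
where the $p_{\alpha,\gamma,\omega}$ are polynomials and $\alpha$ runs through a discrete set of positive rationals. The smallest $\alpha$ that occurs for some $\gamma$ and $\omega$ is $\al$. Moreover there are forms $\omega_1,\dots,\omega_\mu$ whose matrix of integrals over a basis of $H$ has an inverse of size $O(|\lambda|^{M_0})$, for some $M_0$.
\end{Thm}

Take a form for which $\al$ occurs. After adding a general multiple of $dx$, it does not vanish at $0$. We choose the coordinates so that this form is $dx$. Let $Z_z(\gamma)$ be the finite sum of the terms with $\alpha\leq\al+M_0$ in the expansion of $I_z(\gamma,dx)$. For large $r$ there is a unique form $\omega_z\in dx+\sum\CC\,\omega_j$ such that
\begin{equation}\label{E:Z}
Z_z(\gamma)=I_z(\gamma,\omega_z)\qquad\text{for all }\gamma\in H .
\end{equation}
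It is continuous in $z$ and tends to $dx$ when $r\to\infty$. It is $2\pi i$-periodic, because $Z_z$ and $I_z$ transform in the same way under monodromy.

\begin{Rem}
The number $-\al$ is the largest non-trivial pole of $\int|f|^{2s}\square$. This is due to Loeser \cite{Lo} for isolated singularities and to Davis, L\H orincz and Yang \cite{DLY} in general.
\end{Rem}

Lichtin \cite{Li} proved that every root of $b_f$ has the form $-(\nu_i+l)/N_i$. He asked whether $\al$ is the smallest ratio $\nu_i/N_i$ of an exceptional divisor. Koll\'ar \cite{Ko} observed that this minimum depends on the resolution (see Example \ref{Ex:quadric}). Musta\c t\u a and Popa \cite{MP} proved that it is a lower bound for $\al$, and they asked whether $\al$ is always one of the ratios. Chen and Musta\c t\u a \cite{CM} have described $\al$ by higher direct images of logarithmic forms on the resolution. That description does not exclude $l>0$.

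\section{Holomorphic families of stability conditions}\label{sect:families}

In this section, $\cC$ is a triangulated category with $K_0(\cC)\simeq\ZZ^\mu$, and $\|\cdot\|$ is a norm on this lattice. Stability conditions $\sigma=(Z,\cP)$ are those of Bridgeland. We require the support property: $C(\sigma):=\sup\|Y\|/|Z(Y)|$ is finite, where $Y$ runs through the semistable objects. We write $\phi^+(X)$, $\phi^-(X)$ and $m(X)$ for the extreme phases and the mass of $X$. The following facts are standard \cite{Br07,Br08,Ba}.
\begin{itemize}
\item[(S1)] The map $\sigma\mapsto Z$ is a local homeomorphism on $\Stab\cC$, and $C(\sigma)$ is locally bounded. This map has a section through $\sigma$ over the ball of radius $c_0/C(\sigma)$, with $c_0>0$ universal.
\item[(S2)] Given $\sigma$ and a class, there is a neighbourhood $U$ of $\sigma$ with the following property. An object of this class that is semistable somewhere in $U$ is semistable at $\sigma$, and one that is stable at $\sigma$ is stable on $U$.
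\item[(S3)] The functions $\phi^\pm(X)$ and $m(X)$ are continuous. Along a real analytic path, the classes of the Harder--Narasimhan factors of $X$ are piecewise constant.
\end{itemize}
A continuous family $\sigma_z$ is \emph{holomorphic} if its charge $Z_z$ is holomorphic. We call $(z,Y)$ a \emph{semistable pair} if $Y$ is semistable for $\sigma_z$.

\begin{Lem}\label{Lem:max}
Let $\sigma_z$ be a family that is continuous on a compact set $D\subset\CC$ and holomorphic in its interior. For each object $Y$, let $\Psi_Y$ be a real function on $\{z\in D:Z_z(Y)\neq0\}$. Let $M$ be the supremum of $\Psi_Y(z)$ over the semistable pairs, and assume $M<\infty$. Assume also that
\begin{itemize}
\item[(i)] the $\Psi_Y$ with $Y$ in a given class are locally equicontinuous;
\item[(ii)] for each semistable pair $(z,Y)$, some Jordan--H\"older factor $Y'$ of $Y$ satisfies $\Psi_{Y'}(z)\geq\Psi_Y(z)$;
\item[(iii)] for some $\delta>0$, we have $\Delta\Psi_Y\geq\delta$ on the part of the interior where $Y$ is stable and $\Psi_Y>M-\delta$.
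\end{itemize}
Then $M$ is also the supremum over the semistable pairs with $z\in\partial D$.
\end{Lem}

\begin{proof}
Suppose not. For small $\eps>0$, take semistable pairs $(z_j,Y_j)$ along which $\Psi^\eps_Y:=\Psi_Y-\eps\log|Z(Y)|$ tends to its supremum. Their masses are bounded. So we may assume that the class of $Y_j$ is constant and that $z_j\to z_0$. By (S2) and (i) we may even take $z_j=z_0$.

The masses of semistable objects are bounded below on $D$. Hence $\Psi_{Y_j}(z_0)$ is close to $M$ if $\eps$ is small, and $z_0$ is an interior point. The object $Y_j$ is stable for large $j$. Otherwise (ii) would give a factor for which $\Psi^\eps$ is larger by a fixed amount.

By (S2) and (i), there is a fixed disc around $z_0$ on which all these $Y_j$ are stable and $\Psi_{Y_j}>M-\delta$. There $\Delta\Psi^\eps_{Y_j}\geq\delta$. The mean of $\Psi^\eps_{Y_j}$ on the boundary circle therefore exceeds its value at $z_0$ by a fixed amount, a contradiction.
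\end{proof}

The first application is an extension property of Hartogs type.

\begin{Prop}\label{Prop:hartogs}
Let $Z_s$ be a charge that is holomorphic near the ball $\{|s|\leq1\}\subset\CC^2$ and has a continuous lift to $\Stab\cC$ over the sphere. Then the segment from $(1,0)$ to $(0,0)$ lifts to a path starting at the given lift of $(1,0)$.
\end{Prop}

\begin{proof}
Let $C_0$ bound $C(\sigma)$ on the sphere. For $a\in[0,1]$, let $D_a$ be the disc cut out in the ball by $s_1=a$. Suppose that the lift on $\partial D_a$ extends to $D_a$. Apply Lemma \ref{Lem:max} to $\log(\|Y\|/|Z(Y)|)+\eps|s_2|^2$ and let $\eps\to0$. We get $C(\sigma)\leq C_0$ on $D_a$.

By (S1), the lift then propagates to $D_{a'}$ whenever $|a'-a|$ is smaller than a constant independent of $a$. On $\partial D_{a'}$ it is the given lift, by uniqueness of path lifting. Starting from the point $D_1$, we reach $D_0$.
\end{proof}

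The \emph{velocity} of a semistable pair is the number $v=\partial_zZ_z(Y)/Z_z(Y)$. By (S3), along a segment with tangent vector $\zeta$, the derivative of $\pi\phi^\pm(X)$ is of the form $\Im(v\zeta)$. The derivative of $\log m(X)$ is a mean of numbers $\Re(v\zeta)$.

\begin{Prop}\label{Prop:velocity}
Let $\sigma_z$ be holomorphic on $\{\Re z>r_0\}$, with $P(\partial_z)Z_z=0$ for a monic polynomial $P$. Then the velocities are bounded on $\{\Re z\geq r_0+1\}$. Their distance to the convex hull of the roots of $P$ tends uniformly to $0$ when $\Re z\to\infty$.
\end{Prop}

\begin{proof}
We first prove the following claim. Given $d$, $K$ and $\eps$, there is $R$ with this property. Suppose that the family is defined on $|z|\leq R+1$, that $\deg P=d$, and that all roots and all velocities have modulus at most $K$. Then the velocities at $0$ lie within $\eps$ of the convex hull of the roots.

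Put $e_j=\partial_z^jZ(Y)/Z(Y)$. For a semistable pair with $|z|\leq R$, and for $|\zeta|\leq1$, we have
$$|Z_{z+\zeta}(Y)|\leq m_{z+\zeta}(Y)\leq e^K|Z_z(Y)| .$$
Hence $|e_j|\leq j!\,e^K$. For $|u|=1$ and small $\delta>0$, consider
$$\Psi_Y=\Re(ue_1)+\delta\sum_{j<d}|e_j|^2-\delta^2|z|^2 .$$
The vector $(e_j)$ of a semistable object is a convex combination of the vectors of its Jordan--H\"older factors. So (i) and (ii) of Lemma \ref{Lem:max} hold. If $R$ is large in terms of $d$, $K$ and $\delta$, the supremum on $|z|=R$ is smaller than the supremum on the disc. Hence (iii) fails. Now
$$\Delta\Psi_Y=4\delta\Big(\sum_{j<d}|e_{j+1}-e_1e_j|^2-\delta\Big).$$
So there are pairs with $\Psi$ arbitrarily close to its supremum and $e_j=e_1^j+O(\sqrt\delta)$ for $j\leq d$. For these pairs $P(e_1)=O(\sqrt\delta)$, so that $e_1$ is close to a root. Every velocity $v$ at $0$ satisfies $\Re(uv)\leq\Re(ue_1)+O(\delta)$. The claim follows.

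To bound the velocities we use Brody's rescaling. Let $\rho(z)$ be the supremum of their moduli at $z$. It is locally bounded, by the support property. Suppose that $\rho(z'_j)\to\infty$ with $\Re z_j'\geq r_0+1$. Choose $z_j$ almost maximizing $(\frac12-|z-z_j'|)\rho(z)$. Then $\rho(z_j)\to\infty$, and $\rho\leq3\rho(z_j)$ on a disc around $z_j$ of radius $R_j/\rho(z_j)$, with $R_j\to\infty$. In the coordinate $\rho(z_j)(z-z_j)$, the velocities are bounded by $3$ and the roots tend to $0$, whereas $\rho=1$ at the centre. This contradicts the claim.

So the velocities are bounded, and the claim gives the last assertion.
\end{proof}

\section{Thimbles and stability}

In this section, we lift $Z_z$ to a family of stability conditions. Such a lift is expected in general; see \cite{OT}. In one variable it is known from \cite{BQS,HKK}.

Take a general plane through $0$ in the base of a versal unfolding of $f$. This gives a family $f_s$, $s\in\CC^2$. We rescale $s$ so that the ball $|s|\leq1$ is very small; in particular, the critical values are much smaller than $\eta$. On the sphere $|s|=1$ only degenerations of codimension one occur. Thus $f_s$ is a Morse function with distinct critical values, except possibly for one of the following: two Morse points have the same value, or there is one $A_2$ point, unfolded transversally. We identify the relative homology of $f_s$ with $H$ and put
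$$Z_{s,z}(\gamma)=\int_\gamma e^{-\lambda f_s}\omega_z .$$
This is holomorphic in $s$ and continuous in $z$. By (\ref{E:Z}), $Z_{0,z}=Z_z$.

From now on, $\cC$ is the derived Fukaya--Seidel category, over a fixed field, of a Morse function $f_s$ above the disc $|t|\leq2\eta$. A grading of a Lagrangian $X$ is a continuous determination $\varphi_X$ of the argument of $dx|_X$, called its phase. The shift $[1]$ adds $\pi$ to the phase. As a morphism from $X$ to $Y$, an intersection point has degree
\begin{equation}\label{E:degree}
\frac1\pi\Big(\varphi_X-\varphi_Y+\sum\alpha_j\Big),
\end{equation}
where the $\alpha_j\in(0,\pi)$ are the angles from $X$ to $Y$. This convention gives the opposite of the category of \cite{GPS}, which does not affect our statements.

A vanishing path will end on $|t|=\eta$, and will come with a real determination $\vartheta$ of the argument of its end point. We continue it to $t=2\eta$ by a spiral along which the argument goes from $\vartheta$ to $0$. We use the following facts from \cite{Se08,Se09,GPS}.
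\begin{itemize}
\item[(T1)] A graded thimble $T$ defines an object of $\cC$, invariant under isotopy, also when $s$ varies. Taking homology classes identifies $K_0(\cC)$ with $H$.
\item[(T2)] A distinguished system of thimbles, numbered by decreasing $\vartheta$, is a full exceptional collection. For $i<j$, $\Hom^*(T_j,T_i)=0$, and $\Hom^*(T_i,T_j)$ is the Floer cohomology of the two vanishing cycles.
\item[(T3)] Moving the path of $T_{i+1}$ counterclockwise across the critical value of $T_i$ replaces $T_{i+1}$ by the cone of $\Hom^*(T_i,T_{i+1})\otimes T_i\to T_{i+1}$. Here the new thimble is graded by continuity at its critical point. (This fixes the shift: by (\ref{E:degree}), that point is a morphism of degree $0$ from the old thimble to the new one.)
\item[(T4)] There is an exact functor $\partial$ from $\cC$ to the derived Fukaya category of the Milnor fibre. It sends a graded thimble to its graded vanishing cycle, and there are exact sequences
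$$\Hom^{n-j}(X,T)^\vee\to\Hom^j(T,X)\to HF^j(\partial T,\partial X).$$
\end{itemize}
Let $S$ be the Serre functor of $\cC$ and put $\Phi=S[-n]$.

\begin{Lem}\label{Lem:Phi}
For a graded thimble $T$, the object $\Phi T$ is given by the same path and the same grading, with $\vartheta$ replaced by $\vartheta+2\pi$.
\end{Lem}

\begin{proof}
Make $T$ the last object of a distinguished system. Its mutation through all the other objects is $ST$. By (T3), this mutation is obtained by turning the path once counterclockwise around its critical value. This adds $2\pi$ to $\vartheta$. It multiplies the tangent space at the critical point by $e^{i\pi}$, and so adds $n\pi$ to the phase.
\end{proof}

We construct stability conditions on the sphere by gluing, in the spirit of \cite{CP}.

\begin{Def}
Let $T_1,\dots,T_\mu$ be a full exceptional collection. Let $\ell_i\in\CC$ and put $\phi_i=\Im\ell_i/\pi$. For $b\in\RR$, let $\cD_b$ be the extension closure of the $T_i[p]$ with $\phi_i+p>b$. A stability condition is \emph{glued from} $(T_i,\ell_i)$ if $Z(T_i)=e^{\ell_i}$ for all $i$, and $\cP(>b)=\cD_b$ for some $b$.
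\end{Def}

\begin{Lem}\label{Lem:glue}
At most one stability condition is glued from $(T_i,\ell_i)$. There is a constant $R$, depending only on the collection, with the following property. Suppose that every pair $i<j$ satisfies
\begin{itemize}
\item[(a)] $\Re(\ell_j-\ell_i)>R$, \quad or \quad {\rm(b)} $\Im(\ell_j-\ell_i)>R$,
\end{itemize}
except possibly for one pair with $j=i+1$, which satisfies
\begin{itemize}
\item[(c)] $\Hom^*(T_i,T_j)=0$, \quad or
\item[(d)] $\Hom^*(T_i,T_j)$ is concentrated in degree $0$, and $\phi_j-\phi_i>1/4$.
\end{itemize}
Then the glued stability condition exists, and it depends continuously on the $\ell_i$. If {\rm(d)} is not used, one may take any $b$ at distance at least $1/(10\mu)$ from all the sets $\phi_i+\ZZ$.
\end{Lem}

\begin{proof}
For uniqueness we follow \cite{FLZ}. Let $\sigma$ and $\sigma'$ be glued, with $b\leq b'<b+1$. Then $\cD_{b+1}\subset\cD_{b'}\subset\cD_b$. So each of the hearts $\cA=\cP(b',b'+1]$ and $\cA'=\cP'(b',b'+1]$ lies in degrees $[-1,1]$ for the other. For $X\in\cA'$, the truncation triangles for $\cA$ then show that
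$$\tau_{\leq-1}X\in\cA[1]\cap\cA',\qquad\tau_{\geq1}X\in\cA[-1]\cap\cA' .$$
Both objects vanish, because their charges lie in two opposite half-planes. Hence $\cA'=\cA$ and $\sigma'=\sigma$.

For existence, take $b$ at distance at least $1/(10\mu)$ from the sets $\phi_i+\ZZ$. In case (d), take it between the two phases concerned. Define $p_i\in\ZZ$ by $b<\phi_i+p_i<b+1$. By \cite[\S1.4]{BBD}, $\cD_b$ is the aisle of a bounded t-structure. Its heart has finite length, and its simple objects are the intermediate extensions of the $T_j[p_j]$.

These are computed as follows. Start from $X=T_j$. For $i=j-1,\dots,1$ successively, replace $X$ by
$$\cone\Big(\bigoplus_{k\leq p_j-p_i}\Hom^k(T_i,X)\otimes T_i[-k]\to X\Big).$$
At the end put $X_j=X[p_j]$. The cone of $T_j[p_j]\to X_j$ is an extension of objects $T_i[p]$ with $i<j$ and $p>p_i$. Moreover $\Hom^{\leq0}(T_i[p_i],X_j)=0$ for $i<j$. These two properties characterize the intermediate extension.

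At each step only finitely many truncations are possible. So $X$ stays in a finite set of objects that does not depend on the $p_i$. For large $R$, step $i$ therefore does nothing in case (b). It also does nothing in cases (c) and (d). Hence
$$Z(X_j)=(-1)^{p_j}\Big(e^{\ell_j}+\sum_in_ie^{\ell_i}\Big),$$
where the $n_i$ are bounded and only pairs of type (a) occur. For large $R$, all the $Z(X_j)$ lie in the open half-plane of phases $(b,b+1)$. Together with a heart of finite length, such a charge defines a stability condition with the support property. The same heart serves for nearby $\ell_i$, which gives continuity.
\end{proof}

Let $t_i$ be the critical values of a Morse function $f_s$, and put $w_i=-\lambda t_i$. For $0\leq\beta\leq\pi/4$, let $T_i^\beta$ be the thimble over the ray from $t_i$ in the direction $e^{-i(\theta+\beta)}$, with $\vartheta$ close to $-\theta-\beta$. It is graded continuously in $\beta$ at the critical point. In (T2), $i$ comes before $j$ when
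\begin{equation}\label{E:order}
-\beta<\arg(w_j-w_i)<\pi-\beta .
\end{equation}
By stationary phase, $Z_{s,z}(T_i^\beta)=e^{\ell_i}$ with
\begin{equation}\label{E:log}
\Re\ell_i=\Re w_i+O(r),\qquad\Im\ell_i=\Im w_i+\varphi_i+o(1)\qquad(r\to\infty).
\end{equation}
Here $\varphi_i$ is the phase at the critical point for $\beta=0$.

Call $(s,\theta)$ \emph{generic} if $f_s$ is Morse, the $\Im w_i$ are distinct, and no three $w_i$ are collinear. Then, for large $r$, Lemma \ref{Lem:glue} gives a stability condition glued from $(T_i^0,\ell_i)$. We call it \emph{standard}.

By (\ref{E:order}), the lemma applies as well to any $\beta$ for which the rays are disjoint, and \emph{for large $r$ the result is the standard condition}. Indeed, when $\beta$ varies, $T_j^\beta$ changes only when its ray meets some $t_i$. By (T3) it changes by a cone over bounded shifts of $T_i^\beta$. At that moment $\Im(w_i-w_j)$ is a positive multiple of $|\lambda|$. So $\phi_i-\phi_j$ is very large, and $\cD_b$ does not change.

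\begin{Prop}\label{Prop:sphere}
For $r_0$ large, $Z_{s,z}$ has a unique continuous lift $\sigma_{s,z}$ over $\{|s|=1,\ r>r_0\}$ that is standard for each generic $(s,\theta)$ and all sufficiently large $r$. It satisfies $\Phi\sigma_{s,z}=\sigma_{s,z-2\pi i}$.
\end{Prop}

\begin{proof}
Two such lifts agree over each generic $(s,\theta)$, by uniqueness of path lifting in $r$. They agree everywhere by density. The same holds locally in $(s,\theta)$. The standard conditions are equivariant, by Lemma \ref{Lem:Phi}. So by compactness it suffices to construct the lift for $(s,\theta)$ near a given point $(s_0,\theta_0)$.

Take $\beta>0$ so small that, at $(s_0,\theta_0)$, no ray with parameter in $(0,\beta]$ meets a different critical value. Consider two critical points whose values at $s_0$ are different. By (\ref{E:order}) and (\ref{E:log}), they satisfy (a) or (b) near $(s_0,\theta_0)$ for large $r$.

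Suppose first that $f_{s_0}$ is Morse. Two points with the same value have disjoint vanishing cycles. Their thimbles satisfy (c), and they do not change when their order changes. So Lemma \ref{Lem:glue}, applied to the $T_i^\beta$, gives the lift.

Suppose now that $f_{s_0}$ has an $A_2$ point. In suitable coordinates near that point,
$$f_s=t(s)+\tfrac13x_1^3-a(s)x_1+x_2^2+\dots+x_n^2,\qquad da\neq0 .$$
Put $y=\lambda^{2/3}a$, which has three determinations. The three closed sectors
\begin{equation}\label{E:sector}
-\beta\leq\tfrac32\arg y\leq\pi-\beta/2
\end{equation}
cover a neighbourhood of $(s_0,\theta_0)$. Their pairwise intersections are the closures of their interiors. By uniqueness, it is enough to treat one sector.

At each interior point of the sector, the collection $T^{\beta'}$, for a suitable $\beta'\in[\beta/2,\beta]$, is one and the same exceptional collection. It contains two adjacent thimbles $T$, $T'$ that come from the $A_2$ point. In the variable $\lambda^{1/3}x_1$, they are the Airy contours going to $e^{2\pi i/3}\infty$, from $e^{-2\pi i/3}\infty$ and from $+\infty$ respectively.

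Grade them so that the phases agree at the common end. Their vanishing cycles meet in one point, and $\Hom^*(T,T')$ is in degree $0$. In one variable this follows from (\ref{E:degree}), and adding squares does not change it \cite{Se10}. For $y>0$ and $\beta\to0$, the phases of the two contours at the critical points $-\sqrt y$ and $\sqrt y$ are $\pi/2$ and $\pi$.

The uniform stationary phase formula \cite{CFU} gives
$$\frac{Z(T')}{Z(T)}=q(y)(1+o(1)),\qquad q(y)=\frac{e^{i\pi/3}\Ai(e^{-2\pi i/3}y)}{\Ai(y)},$$
uniformly on the sector when $s\to s_0$ and $r\to\infty$. On $-\pi/6\leq\arg y\leq2\pi/3$ neither Airy function vanishes, and
$$\log q=\tfrac43y^{3/2}+\tfrac{i\pi}2+o(1)\qquad(y\to\infty).$$
This branch of $\log q$ agrees with (\ref{E:log}).

We claim that $\arg q\geq\pi/3$ for $0\leq\arg y\leq2\pi/3$. For $y\geq0$ we have $2q=1+i\Bi(y)/\Ai(y)$, and $\Bi/\Ai$ increases from $\sqrt3$. The other boundary ray is handled by the identity $q(e^{2\pi i/3}\bar y)=1/\overline{q(y)}$. The claim follows by the minimum principle.

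So the pair $(T,T')$ satisfies (d) where $\arg y\geq0$. On the rest of the sector, it satisfies (a) when $|y|$ exceeds a constant independent of $\beta$. For smaller $|y|$ it satisfies (d), provided $\beta$ is small enough. Lemma \ref{Lem:glue} now gives the lift on the closed sector.
\end{proof}

\begin{Thm}\label{Thm:family}
The charge $Z_z$ lifts to a holomorphic family $\sigma_z\in\Stab\cC$ on $\{r>r_0\}$, with $\Phi\sigma_z=\sigma_{z-2\pi i}$.
\end{Thm}

\begin{proof}
For each $z$, apply Proposition \ref{Prop:hartogs} to $Z_{s,z}$, and let $\sigma_z$ be the end point of the lifted segment. The starting points depend continuously on $z$. So do the end points, by the monodromy theorem for local homeomorphisms. Equivariance follows from uniqueness of path lifting.
\end{proof}

\section{Growth of the Serre functor}

In this section and the next, $T_1,\dots,T_\mu$ is a fixed distinguished system and $G=\bigoplus T_i$. We shift the $T_i$ so that the morphisms between distinct ones have degree at least $2$. They are then the simple objects of a semisimple heart. Put
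$$\tp(X)=\max\{p:\Hom(G[p],X)\neq0\}.$$
The object $X$ is an iterated extension of objects $T_i[p]$ with $p\leq\tp(X)$. Hence $\phi^+(X)-\tp(X)$ is bounded, uniformly on compact subsets of $\Stab\cC$.

The upper Serre dimension \cite{EL} is $\overline{\Sdim}\,\cC=\limsup\tp(S^kG)/k$. The global dimension \cite{IQ} is the infimum $\gldim\cC$ of the numbers
$$\gldim\sigma=\sup\{\phi(Y')-\phi(Y):Y,Y'\text{ semistable},\ \Hom(Y,Y')\neq0\}.$$
One always has $\overline{\Sdim}\,\cC\leq\gldim\cC$ \cite{KOT}. For simple singularities both are known to equal the conformal dimension $n-2\al$ \cite{IQ,KOT}.

\begin{Thm}\label{Thm:serre}
For every isolated singularity, $\lim\tp(\Phi^kG)/k=-2\al$, and
$$\overline{\Sdim}\,\cC=\gldim\cC=n-2\al .$$
\end{Thm}

\begin{proof}
Equivariance gives $\phi_z^+(\Phi^kX)=\phi^+_{z+2\pi ik}(X)$. Proposition \ref{Prop:velocity} applies to $\sigma_z$, with real roots at most $-\al$. Given $\eps>0$, we therefore have, for $r$ large and all $X$,
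$$\phi_z^+(\Phi X)\leq\phi_z^+(X)-2\al+\eps .$$
This shows that $\limsup\tp(\Phi^kG)/k\leq-2\al$. If $\Hom(Y,Y')\neq0$, then $\Hom(Y',SY)\neq0$. So it also shows that $\gldim\sigma_z\leq n-2\al+\eps$. It remains to bound $\tp(\Phi^kG)$ from below.

First, $z\mapsto\phi_z^+(X)$ is subharmonic for every $X\neq0$. Indeed, let $Y\to X$ be the first Harder--Narasimhan factor at $z_0$, with cone $X'$. We have $\phi^+(Y)\leq\max(\phi^+(X),\phi^+(X')-1)$. Near $z_0$ this gives
\begin{equation}\label{E:touch}
\pi\phi_z^+(X)\geq\pi\phi_z^+(Y)\geq\arg Z_z(Y),
\end{equation}
with equality at $z_0$. The right hand side is harmonic.

Next, the exponent $\al$ occurs in $Z_z(T_i)$ for some $i$, and $m(T_i)\geq|Z(T_i)|$. So the velocities cannot all have real part at most $-\al-\eps$ for large $r$. Hence there are semistable pairs $(z_j,Y_j)$ with $\Re z_j\to\infty$ whose velocities tend to $-\al$. The functions
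$$u_j(\zeta)=\pi\big(\phi^+_{z_j+\zeta}(Y_j)-\phi_{z_j}(Y_j)\big)$$
are subharmonic and uniformly Lipschitz. Let $u$ be a limit of a subsequence. Since the imaginary parts of all velocities tend to $0$, the function $u$ depends only on $\Im\zeta$. It is therefore convex.

The second derivatives of $Z_z(Y_j)/Z_{z_j}(Y_j)$ are bounded near $z_j$, as in the proof of Proposition \ref{Prop:velocity}. The second inequality of (\ref{E:touch}) holds on a disc of fixed size. Thus $u(i\theta)\geq-\al\theta-O(\theta^2)$ near $0$, and $u(0)=0$. By convexity $u(2\pi ik)\geq-2\pi k\al$.

Now fix $k$ and $r_1\geq r_0+1$, and put $\Psi_Y(z)=\phi_z^+(\Phi^kY)-\phi_z^+(Y)$. We have just shown that its supremum over the semistable pairs with $\Re z\geq r_1$ is at least $-2k\al$. The $\Psi_Y$ are uniformly bounded and uniformly Lipschitz. They satisfy (ii) of Lemma \ref{Lem:max}, and they are subharmonic where $Y$ is stable. Apply that lemma on large half-discs to
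$$\Psi_Y-\eps\log|z-r_1+1|+\eps'|z|^2 .$$
Let first $\eps'\to0$, then the radius tend to infinity, then $\eps\to0$. We find that the supremum on the line $\Re z=r_1$ is at least $-2k\al$. By equivariance we may restrict to a compact segment of this line. There $\Psi_Y\leq\tp(\Phi^kG)+C$, with $C$ independent of $k$ and $Y$. Hence $\tp(\Phi^kG)\geq-2k\al-C$.
\end{proof}

\section{Return to the resolution}\label{sect:resolution}

In this section, the notation and hypotheses are those of the Introduction. The strict transform is $E_0$, with $\nu_0=N_0=1$, and we put $r_i=\nu_i/N_i$. Symplectic models of the monodromy adapted to a resolution were introduced by McLean \cite{McL} and by Fern\'andez de Bobadilla and Pe\l ka \cite{FP}. A metric of Poincar\'e type is enough here.

Put $\tau=-\log|f|$ and $L_i=-\log\|s_i\|$, where $s_i$ is the canonical section of $\mathcal O(E_i)$. Choose the hermitian metrics so that $L_i$ is constant away from the origin for $i\neq0$, and so that $\sum N_iL_i-\tau$ is constant. Let $-\sum b_iE_i$ be a relatively ample exceptional divisor. Take $C$ large, and add large constants to the $L_i$. Then
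$$\kappa=C|x|^2-\sum b_iL_i-\sum\log L_i$$
is a K\"ahler potential on $B\setminus f^{-1}(0)$. We normalize $d^c$ by $d^c\log|x_1|=d\arg x_1$. The form $dd^c\kappa$ is the sum of $\sum L_i^{-2}dL_i\wedge d^cL_i$ and of a form comparable to a K\"ahler form on the resolution.

Near $\partial B$, the function $\kappa-C|x|^2$ is constant on each fibre of $f$. Linear interpolation between $\kappa$ and $|x|^2$ therefore makes the fibres
$$F_{\tau+i\theta}=B\cap\{f=e^{-\tau-i\theta}\}$$
into a family of Liouville domains over a contractible base. So we may compute the Fukaya category of the fibre, and its monodromy, with $dd^c\kappa$. Near $\partial B$ the parallel transport has Euclidean speed $O(e^{-\tau})$. Thus the compact Lagrangians transported below stay away from the boundary.

We grade the fibres by $\Omega=f\,dx/df$. Put
$$p_i=N_iL_i,\qquad c=\frac{\sum r_ip_i^2}{\sum p_i^2}.$$

\begin{Lem}\label{Lem:phase}
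The following estimates hold uniformly for large $\tau$.
\begin{itemize}
\item[(i)] Under parallel transport in the direction $\partial_\tau$, the phase of a Lagrangian plane changes at the rate $O(1/\tau)$.
\item[(ii)] Under parallel transport in the direction $\partial_\theta$, it changes at the rate $-c+O(1/\tau)$, and $c$ changes at the rate $O(1/\tau)$.
\item[(iii)] Under the Hamiltonian field $-J\nabla(c|_F)$ of a fibre $F$, it changes at the rate
$$2\,\frac{\sum(r_i-c)^2p_i^3}{\sum p_i^2}+O(1).$$
\end{itemize}
\end{Lem}

\begin{proof}
Near a point $x$, take coordinates $z_j$ on the resolution in which the nearby divisors are $\{z_i=0\}$. Replace each such $z_i$ by $(\log z_i)/L_i(x)$. We obtain charts of a fixed size on local coverings. In these charts the metric, its inverse, and the functions $L_i/L_i(x)$ and $c$ have bounded derivatives of each order.

Let $\rho_i=|z_i|$. We have $dL_j(\rho_i\partial_{\rho_i})=-\delta_{ij}+O(\rho_i)$ and $d^cL_j(\rho_i\partial_{\rho_i})=O(\rho_i)$. The form of the metric then gives $\nabla L_i=-L_i^2\rho_i\partial_{\rho_i}+O(1)$. Hence
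\begin{equation}\label{E:gram}
dp_j(\nabla p_i)=\delta_{ij}p_i^2+O(\tau),\qquad dp_j(J\nabla p_i)=O(\tau).
\end{equation}
In particular $|\nabla\tau|$ is comparable to $\tau$.

In our charts, $\Omega$ is a constant multiple of $\prod z_i^{\nu_i}\,\Omega_0$, where $\Omega_0$ is bounded in $C^1$ and bounded below on the fibres. Lagrangian planes are uniformly totally real. So under a field $\xi$ that maps fibres symplectically to fibres, the phase changes at the rate
$$\sum\nu_i\,d\arg z_i(\xi)+O(\|\xi\|_{C^1})=dA(J\xi)+O(\|\xi\|_{C^1}),\qquad A=\sum r_ip_i .$$
The horizontal lifts of $\partial_\tau$ and $\partial_\theta$ are $\xi_0=\nabla\tau/|\nabla\tau|^2$ and $J\xi_0$. Their $C^1$ norms are $O(1/\tau)$. Now (i) and (ii) follow from (\ref{E:gram}).

For (iii), the rate is $(dA-c\,d\tau)(\nabla(c|_F))+O(1)$. By (\ref{E:gram}), the horizontal part of $dA-c\,d\tau=\sum(r_i-c)\,dp_i$ is $O(1)$. So we may replace $\nabla(c|_F)$ by $\nabla c$. Since $dc=2\sum(r_i-c)p_i\,dp_i/\sum p_i^2$, a last use of (\ref{E:gram}) gives the result.
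\end{proof}

\begin{Thm}\label{Thm:main}
Under hypotheses $(1)$ and $(2)$ of the Introduction, $\al=\nu_i/N_i$ for some $i$. In particular, if $\al\neq1$, then $\al$ is the ratio of an exceptional divisor.
\end{Thm}

\begin{proof}
Suppose not, and choose $\eps>0$ such that $|r_i-\al|>5\eps$ for all $i$. Transport the graded vanishing cycles $V_i=\partial T_i$ radially to $F=F_\tau$. By Lemma \ref{Lem:phase}(i), their phases are $O(\log\tau)$.

Let $\psi$ denote the graded transport from $\theta$ to $\theta+2\pi$. By Lemma \ref{Lem:Phi}, $\psi^kV_i\simeq\partial\Phi^kT_i$. So Theorem \ref{Thm:serre} gives, for large $k$:
\begin{equation}\label{E:built}
\psi^kV_l\text{ is an iterated extension of objects }V_i[p]\text{ with }p\leq-2k(\al-\eps).
\end{equation}
We may assume $\eps<\al$, so that these $p$ are negative. By Lemma \ref{Lem:phase}(ii), there is $\delta>0$ such that, for $0\leq k\leq\delta\tau$ and $x\in\psi^kV_l$,
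\begin{equation}\label{E:rot}
\big|\varphi_{\psi^kV_l}(x)/\pi+2k\,c(x)\big|\leq2k\eps+O(\log\tau).
\end{equation}

We now localize Floer cohomology. The construction is a finite version of the relative theory of Varolgunes \cite{Va}, in an index-bounded situation similar to that of \cite{DGPZ}. Let $\chi$ be a smooth function that equals $1$ up to $\al-4\eps$, vanishes from $\al+4\eps$ on, and has negative derivative in between. Put $h=R\,\chi(c)$ on $F$. Near $\partial F$ the function $c$ is close to $r_0=1$, so $h$ is constant there. Let $Y^\pm$ be the image of a graded Lagrangian $Y$ under the time one map of $\pm J\nabla h$.

Fix a large $\tau$, finitely many closed exact graded Lagrangians in $F$, and a bounded range of degrees. In the next lemma these data are fixed before $R$. Transversality is obtained by arbitrarily small perturbations.

\begin{Lem}\label{Lem:split}
When $R\to\infty$, the generators of $CF(X,Y^\pm)$ in the given range are of two kinds. The \emph{low} ones have $c\leq\al-4\eps+o(1)$, and the \emph{high} ones have $c\geq\al+4\eps-o(1)$. One kind spans a subcomplex and the other the quotient. Let $H_\pm^j(X,Y)$ be the cohomology of the low generators. For large $R$:
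\begin{itemize}
\item[(i)] if $X$ is an iterated extension of objects $X_i[p_i]$, and $H_+^{j-p_i}(X_i,Y)=0$ for all $i$, then $H_+^j(X,Y)=0$;
\item[(ii)] $H_+^j(\psi^kX,\psi^kY)\simeq H_+^j(X,Y)$, for a fixed $k$;
\item[(iii)] $H_-^j(X,Y)$ is dual to $H_+^{n-1-j}(Y,X)$.
\end{itemize}
\end{Lem}

\begin{proof}
The time one map moves a point $x$ along $\mp J\nabla(c|_F)$ for the time $\ell=R|\chi'(c(x))|$. Its differential is the differential of that flow composed with a transvection. Along a linear path of transvections, the value of $\Omega$ on a frame is an affine function. So the transvection changes phases by less than $\pi$.

Where $\chi'\neq0$ we have $|r_i-c|>\eps$ for all $i$. There, for large $\tau$, the rate in Lemma \ref{Lem:phase}(iii) is at least $1$. Hence, at corresponding points,
\begin{equation}\label{E:wrap}
\pm(\varphi_{Y^\pm}-\varphi_Y)\geq\ell-\pi .
\end{equation}
By (\ref{E:degree}), $\ell$ is bounded independently of $R$ on the generators in the given range. Thus $\chi'(c)=O(1/R)$ at these generators, which gives the two kinds.

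Up to a global sign, the action of a generator is $h+O(1+\ell)$. It is therefore $R(1+o(1))$ for low generators and $o(R)$ for high ones. The action filtration gives the subcomplex and the quotient.

In (i), a twisted complex, its isomorphism with $X$, the inverse of this isomorphism and the homotopies involve finitely many Floer cochains between fixed Lagrangians. These cochains act on the complexes $CF(\,\cdot\,,Y^+)$. By the energy identity they respect the action filtration up to a constant independent of $R$. For large $R$ they therefore respect the splitting into two kinds, and they act on the low parts. This proves (i).

For (ii), transport $X$ and $Y$ through the fibres $F_{\tau+i\theta}$, $0\leq\theta\leq2\pi k$, and use $R\chi(c)$ on each fibre. The estimates above are uniform on this compact family. So no generator of degree near $j$ crosses the middle of the action gap, and continuation gives the isomorphism.

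Finally, (iii) is Poincar\'e duality for $CF(X,Y^-)\simeq CF(X^+,Y)$.
\end{proof}

\emph{End of the proof of Theorem \ref{Thm:main}.} Let $m$ be a large integer. Put
$$k=\lceil m(\al+\eps)/\eps\rceil,\qquad\tau=k/\delta .$$
Then $m\leq k$ and $\log\tau=o(m)$. To test a given degree, we use a range containing all the degrees that occur below, and then take $R$ large.

By (\ref{E:degree}), (\ref{E:rot}) and (\ref{E:wrap}), the low generators of $CF(V_i,(\psi^kV_l)^+)$ have degree at most $2k(\al-2\eps)$. With (\ref{E:built}) and Lemma \ref{Lem:split}(i), we get $H_+^j(\psi^kV_i,\psi^kV_l)=0$ for $j>-2k\eps$. By Lemma \ref{Lem:split}(ii),
$$H_+^j(V_i,V_l)=0\qquad\text{for }j>-2k\eps\text{ and all }i,l .$$
Apply (\ref{E:built}) and Lemma \ref{Lem:split}(i) again, now with $m$. We get $H_+^j(\psi^mV_l,V_i)=0$ in the same degrees. By duality,
$$H_-^j(V_i,\psi^mV_l)=0\qquad\text{for }j<2k\eps .$$
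On the other hand, by (\ref{E:rot}) and (\ref{E:wrap}), the high generators of $CF(V_i,(\psi^mV_l)^-)$ have degree at least $2m(\al+2\eps)$. Floer cohomology is invariant under Hamiltonian isotopy. So, for all large $m$,
$$HF^j(V_i,\psi^mV_l)=0\qquad\text{for }j<2m(\al+\eps).$$

By Serre duality, the first term of the exact sequence in (T4) is $\Hom^j(T,\Phi X)$. Hence, for $j<2m(\al+\eps)$, the space $\Hom^j(G,\Phi^mG)$ is a quotient of $\Hom^j(G,\Phi^{m'}G)$ for every $m'\geq m$. The latter vanishes for large $m'$, by Theorem \ref{Thm:serre}. Thus $\tp(\Phi^mG)\leq-2m(\al+\eps)$ for all large $m$. This contradicts Theorem \ref{Thm:serre}.
\end{proof}

\section{Examples}

\begin{Ex}\label{Ex:quadric}
Let $n\geq3$ and $f=x_1^2+\dots+x_n^2$, so that $\al=n/2$. Blowing up the origin gives $(\nu_1,N_1)=(n,2)$. Now blow up repeatedly the intersection of the strict transform with the last exceptional divisor. This adds the ratios
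$$\frac{n+1}3>\frac{n+2}4>\frac{n+3}5>\cdots,$$
which are all smaller than $\al$. So the divisor of Theorem \ref{Thm:main} need not have the smallest exceptional ratio, and it may be preceded by arbitrarily many others. Here $\cC$ is generated by one exceptional object and $S$ is the identity, in agreement with Theorem \ref{Thm:serre}.
\end{Ex}

\begin{Ex}
Let $n=3$ and $f=x^p+y^q+z^r+xyz$ with $1/p+1/q+1/r<1$. This germ is not quasi-homogeneous, and its monodromy has a Jordan block of size $2$. So no positive power of $S$ is a shift. The singularity is log canonical and not rational, hence $\al=1$. Theorem \ref{Thm:serre} gives $\overline{\Sdim}\,\cC=\gldim\cC=1$.

The suspension $f+w^2$ is a rational singularity with minimal exponent $3/2$. By Theorem \ref{Thm:main}, each of its resolutions satisfying $(2)$ has an exceptional divisor with $2\nu_i=3N_i$.
\end{Ex}

\begin{thebibliography}{99}
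\bibitem{AGV} V. I. Arnold, S. M. Gusein-Zade and A. N. Varchenko, \emph{Singularities of differentiable maps II}, Birkh\"auser, 1988.
\bibitem{Ba} A. Bayer, \emph{A short proof of the deformation property of Bridgeland stability conditions}, Math. Ann. 375 (2019).
\bibitem{BBD} A. Beilinson, J. Bernstein and P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).
\bibitem{Br07} T. Bridgeland, \emph{Stability conditions on triangulated categories}, Ann. of Math. 166 (2007).
\bibitem{Br08} T. Bridgeland, \emph{Stability conditions on K3 surfaces}, Duke Math. J. 141 (2008).
\bibitem{BQS} T. Bridgeland, Y. Qiu and T. Sutherland, \emph{Stability conditions and the $A_2$ quiver}, Adv. Math. 365 (2020).
\bibitem{CM} Q. Chen and M. Musta\c t\u a, \emph{A birational description of the minimal exponent}, preprint, 2025.
\bibitem{CFU} C. Chester, B. Friedman and F. Ursell, \emph{An extension of the method of steepest descents}, Proc. Cambridge Philos. Soc. 53 (1957).
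\bibitem{CP} J. Collins and A. Polishchuk, \emph{Gluing stability conditions}, Adv. Theor. Math. Phys. 14 (2010).
\bibitem{DLY} D. Davis, A. C. L\H orincz and R. Yang, \emph{Archimedean zeta functions, singularities, and Hodge theory}, preprint, 2024.
\bibitem{DGPZ} A. Dickstein, Y. Ganor, L. Polterovich and F. Zapolsky, \emph{Symplectic topology and ideal-valued measures}, Selecta Math. 30 (2024).
\bibitem{EL} A. Elagin and V. Lunts, \emph{Three notions of dimension for triangulated categories}, J. Algebra 569 (2021).
\bibitem{FP} J. Fern\'andez de Bobadilla and T. Pe\l ka, \emph{Symplectic monodromy at radius zero and equimultiplicity of $\mu$-constant families}, Ann. of Math. 200 (2024).
\bibitem{FLZ} L. Fu, C. Li and X. Zhao, \emph{Stability manifolds of varieties with finite Albanese morphisms}, Trans. Amer. Math. Soc. 375 (2022).
\bibitem{GPS} S. Ganatra, J. Pardon and V. Shende, \emph{Sectorial descent for wrapped Fukaya categories}, J. Amer. Math. Soc. 37 (2024).
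\bibitem{HKK} F. Haiden, L. Katzarkov and M. Kontsevich, \emph{Flat surfaces and stability structures}, Publ. Math. IH\'ES 126 (2017).
\bibitem{IQ} A. Ikeda and Y. Qiu, \emph{$q$-Stability conditions on Calabi--Yau-$\mathbb X$ categories}, Compos. Math. 159 (2023).
\bibitem{KOT} K. Kikuta, G. Ouchi and A. Takahashi, \emph{Serre dimension and stability conditions}, Math. Z. 299 (2021).
\bibitem{Ko} J. Koll\'ar, \emph{Singularities of pairs}, Proc. Sympos. Pure Math. 62, Part 1, 1997.
\bibitem{Li} B. Lichtin, \emph{Poles of $|f(z,w)|^{2s}$ and roots of the $B$-function}, Ark. Mat. 27 (1989).
\bibitem{Lo} F. Loeser, \emph{Quelques cons\'equences locales de la th\'eorie de Hodge}, Ann. Inst. Fourier 35 (1985).
\bibitem{Ma74} B. Malgrange, \emph{Int\'egrales asymptotiques et monodromie}, Ann. Sci. \'Ecole Norm. Sup. 7 (1974).
\bibitem{Ma75} B. Malgrange, \emph{Le polyn\^ome de Bernstein d'une singularit\'e isol\'ee}, Lecture Notes in Math. 459, 1975.
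\bibitem{McL} M. McLean, \emph{Floer cohomology, multiplicity and the log canonical threshold}, Geom. Topol. 23 (2019).
\bibitem{MP} M. Musta\c t\u a and M. Popa, \emph{Hodge ideals for $\mathbb Q$-divisors, $V$-filtration, and minimal exponent}, Forum Math. Sigma 8 (2020).
\bibitem{OT} T. Otani and A. Takahashi, \emph{Gamma integral structure for an invertible polynomial of chain type}, arXiv:2101.11373.
\bibitem{Se08} P. Seidel, \emph{Fukaya categories and Picard--Lefschetz theory}, European Mathematical Society, 2008.
\bibitem{Se09} P. Seidel, \emph{Symplectic homology as Hochschild homology}, Proc. Sympos. Pure Math. 80, Part 1, 2009.
\bibitem{Se10} P. Seidel, \emph{Suspending Lefschetz fibrations, with an application to local mirror symmetry}, Comm. Math. Phys. 297 (2010).
\bibitem{Va} U. Varolgunes, \emph{Mayer--Vietoris property for relative symplectic cohomology}, Geom. Topol. 25 (2021).
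\end{thebibliography}

\end{document}
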